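\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathsf N}
\renewcommand{\P}{\mathsf P}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\norm}[1]{\lVert#1\rVert}
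\newcommand{\bn}[1]{\lVert#1\rVert_{\mathrm b}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}

\title{Embedding Kleinian group von Neumann algebras\\ into the free group factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the von Neumann algebra of every finitely generated discrete subgroup of $\PSL_2(\C)$ embeds into the free group factor $L\F_2$. This includes the fundamental groups of all closed and all cusped finite-volume hyperbolic $3$-manifolds, although these groups are nonamenable and have vanishing $\ell^2$-Betti numbers. The main tool is a stability theorem: on any complete orientable hyperbolic $3$-manifold, a graded connection with small traceless curvature can be made flat after taking a free product with $L\F_\infty$. We combine it with a decomposition of hyperbolic space along widely separated quasi-Fuchsian walls.
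\end{abstract}

\section{Introduction}

Which groups $\Gamma$ admit a trace-preserving embedding $L\Gamma\subseteq L\F_2$? Much of the structure theory of free group factors can be read as a list of obstructions. Connes and Jones excluded infinite groups with property (T) \cite{CJ85}. Ozawa's solidity theorem \cite{Oza04} and the strong solidity theorem of Ozawa and Popa \cite{OP10} exclude large commutants and large normalizers. Peterson's theory of derivations excludes diffuse $L^2$-rigid algebras \cite{Pet09}. The question is discussed by Popa in \cite{Pop21}, where it is related to the untwisting of cocycle actions and to treeability, and a form of it is named as a motivating problem in \cite{PetList}.

Positive results have come from groups that are close to free groups. Shlyakhtenko recently proved that the von Neumann algebra of a closed orientable hyperbolic surface group is a free group factor \cite{Shl26}, and all interpolated free group factors are now known to be isomorphic \cite{OAI26}. Surface groups are treeable and have positive first $\ell^2$-Betti number. On the other side, $L^2$-rigidity was proposed as the von Neumann algebraic counterpart of the condition $\beta_1^{(2)}(\Gamma)=0$, see \cite{Pet09,PS12}. This suggests that a nonamenable group with $\beta^{(2)}_1(\Gamma)=0$ should not embed.

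Lattices in $\PSL_2(\C)$ are a natural test for this expectation. Their first cohomology with coefficients in the regular representation vanishes, but they have proper cocycles into tempered representations. They therefore lie between the coefficients allowed in $L^2$-rigidity and those allowed in the coarse rigidity of Kumar and Wirth \cite{KW26}. The results of \cite{KW26} apply to them, and show that their factors share $\omega$-solidity and stable solidity with $L\F_2$. Our main result is that these factors are subfactors of $L\F_2$.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:A}
For every finitely generated discrete subgroup $\Gamma\leq\PSL_2(\C)$ there is a trace-preserving embedding $L\Gamma\hookrightarrow L\F_2$.
\end{theorem}

For instance, $L(\PSL_2(\mathbb Z[i]))$ embeds into $L(\PSL_2(\mathbb Z))$, and so does the factor of every hyperbolic knot group and of every closed hyperbolic $3$-manifold. Every property of $L\F_2$ that passes to subalgebras thus holds for these algebras. In the other direction, we obtain subfactors of $L\F_2$ that are far from free.

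\begin{corollary}[Corollary \ref{cor:lattice}]
Let $\Gamma$ be a lattice in $\PSL_2(\C)$. Then $L\Gamma$ is a nonamenable subfactor of $L\F_2$ that is not isomorphic to an interpolated free group factor. It is not $L^2$-rigid, although $\beta_1^{(2)}(\Gamma)=0$.
\end{corollary}

The proof of Theorem \ref{thm:A} is a deformation argument. Suppose that $\P$ is a cocycle crossed product by $\Gamma$, for example the von Neumann algebra of a free group that surjects onto $\Gamma$. If the cocycle can be untwisted, then $L\Gamma\subseteq\P$; this is the point of view of \cite{CJ85,Pop21}. Geometrically, an untwisting is a flat connection on a bundle over $\Gamma\backslash\HH^3$ whose holonomies have the prescribed degrees. We call connections with this property of the holonomies \emph{graded} (Definition \ref{def:conn}). Our second result says that small curvature is enough.

\begin{theorem}[Theorem \ref{thm:flat}]\label{thm:B}
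There is a universal $\eps_0>0$ with the following property. Let $\Gamma\leq\PSL_2(\C)$ be discrete and torsion-free, and let $\P$ be a $\Gamma$-graded tracial von Neumann algebra. If $\P$ admits a graded connection whose curvature satisfies $\tau(F)=0$ and $\norm F\leq\eps_0$, then $L\Gamma$ embeds into $\P*L\F_\infty$.
\end{theorem}

The implicit function theorem is not available here, since zero lies in the spectrum of the Laplacian on $1$-forms of $\HH^3$. We make use of this degeneracy. It provides semicircular $1$-forms $\theta$ of size one with $d_A\theta$ very small. In the formula
\[
F_{A+\theta}=F_A+d_A\theta+\theta\wedge\theta
\]
we then choose the covariance of $\theta$ so that the conditional expectation of $\theta\wedge\theta$ is a large negative multiple of $F_A$, up to an exact form and a small error. Many small free increments of this kind halve the curvature. Letting a quadratic term remove an error is the principle of convex integration \cite{Nas54} and of Hessian descent for random equations \cite{MS23}. The estimate that makes the multiple large is based on an identity of Donnelly and Xavier \cite{DX84}.

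To produce connections of small curvature, we cut along quasi-Fuchsian surfaces and interpolate slowly between the two sides. The necessary surfaces and finite covers come from the work of Kahn--Markovic \cite{KM12}, Cooper--Futer \cite{CF19}, Agol \cite{Ago13} and Wise \cite{Wis21}. We select the walls as in \cite{BW12} and divide them into widely separated families, in the spirit of the coloring in \cite{Ago13}. Theorem \ref{thm:B} is applied once for each family, so that errors do not accumulate. The argument does not use \cite{Shl26,OAI26}. It is specific to dimension three and gives no information about lattices in $\mathrm{SO}(n,1)$ for $n\geq4$.

Section \ref{sec:prelim} introduces graded algebras, graded connections and semicircular noise. Section \ref{sec:tech} contains the analytic estimates, from which Theorem \ref{thm:B} is deduced in Section \ref{sec:flat}. Section \ref{sec:surf} treats the interpolation problem on surfaces. Theorem \ref{thm:A} is proved in Section \ref{sec:main}, and Section \ref{sec:cons} records some consequences.

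\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}

Tracial von Neumann algebras have separable predual, and embeddings preserve the trace $\tau$. We call a tracial von Neumann algebra \emph{embeddable} if it embeds into $L\F_\infty$, or equivalently into $L\F_2$. Abelian algebras are embeddable. The class is closed under subalgebras and countable free products, and also under matrix amplifications because $M_m(L\F_\infty)\cong L\F_\infty$ \cite{VDN92}. If $\Gamma_0\leq\Gamma$ has index $m$, then induction embeds $L\Gamma$ into $M_m(L\Gamma_0)$. Hence $L\Gamma$ is embeddable as soon as $L\Gamma_0$ is.

We write $\HH$ for hyperbolic $3$-space. Using the metric and the Hodge star, we identify $1$-forms and $2$-forms with vector fields, so that the exterior derivative becomes $\curl$ on $1$-forms and $\dv$ on $2$-forms. Operator-valued forms are smooth for the operator norm, and $\norm\omega$ is the supremum of $\norm{\omega(X_1,\dots,X_k)}$ over all points and all unit vectors. Inner products are linear in the second variable. The letter $C$ and the symbol $O(\cdot)$ refer to universal constants, which may change from line to line.

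\subsection{Graded algebras and graded connections}

A \emph{$\Gamma$-graded algebra} is a tracial von Neumann algebra $\P$ together with a von Neumann subalgebra $\N$, a group $\G\leq\U(\P)$ generating $\P$, and a surjective homomorphism $\deg\colon\G\to\Gamma$ with kernel $\U(\N)$, such that $\tau(u)=0$ whenever $\deg u\neq e$. Thus $\P$ is a cocycle crossed product of its \emph{neutral part} $\N$ by $\Gamma$. We regard $\G$ as a Banach--Lie group with open subgroup $\U(\N)$. The basic example comes from a surjection $\tilde\Gamma\to\Gamma$ with kernel $K$:
\begin{equation}\label{eq:example}
\P=M_m(L\tilde\Gamma),\qquad \N=M_m(LK),\qquad \G=\U(\N)\tilde\Gamma .
\end{equation}

\begin{definition}\label{def:conn}
Let $\Gamma\leq\PSL_2(\C)$ be discrete and torsion-free, and let $\P$ be $\Gamma$-graded. A \emph{graded connection} is a principal $\G$-bundle with a smooth connection over $\Gamma\backslash\HH$, together with an identification of its quotient by $\U(\N)$ with the $\Gamma$-bundle $\HH\to\Gamma\backslash\HH$. It is \emph{traceless} if its curvature $F$ satisfies $\tau(F)=0$.
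\end{definition}

The total space is a principal $\U(\N)$-bundle over $\HH$ and is therefore trivial. So a graded connection is described by a skew-adjoint $\N$-valued $1$-form $A$ on $\HH$ and smooth maps $c_\gamma\colon\HH\to\deg^{-1}(\gamma)$ such that
\[
c_{\gamma\gamma'}(x)=c_\gamma(\gamma'x)c_{\gamma'}(x),\qquad \gamma^*A=c_\gamma Ac_\gamma^*-(dc_\gamma)c_\gamma^* .
\]
The curvature is $F=dA+A\wedge A$, where $(A\wedge A)(X,Y)=[A(X),A(Y)]$. A form $\omega$ is \emph{equivariant} if $\gamma^*\omega=c_\gamma\omega c_\gamma^*$ for all $\gamma$. Adding an equivariant skew-adjoint $1$-form to $A$ gives another graded connection. The subscript $A$ in $d_A$, $\curl_A$, $\dv_A$ indicates the covariant derivative $\nabla+[A,\cdot\,]$.

Let $U(y,x)\in\U(\N)$ be the parallel transport of $d+A$ along the geodesic from $x$ to $y$. Then
\begin{equation}\label{eq:Uequiv}
U(\gamma y,\gamma x)=c_\gamma(y)U(y,x)c_\gamma(x)^* .
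\end{equation}
For fixed $x$, put $r=d(x,\cdot)$ and define the $1$-form $a_x$ by $(d+A)U(\cdot,x)=a_xU(\cdot,x)$. The connection $A-a_x$ on $\HH$ is flat, and
\begin{equation}\label{eq:radial}
a_x(\partial_r)=0,\qquad \norm{a_x}\leq\norm F,\qquad F=d_Aa_x-a_x\wedge a_x .
\end{equation}
To see the norm bound, work in the gauge $U(\cdot,x)$ and let $J$ be a normal Jacobi field of length $\sinh r$ along a ray from $x$. Then $\partial_r(a_x(J))=F(\partial_r,J)$, so $\norm{a_x(J)}\leq\norm F(\cosh r-1)$. Integrating $a_x$ from $y$ to $z$ gives
\begin{equation}\label{eq:triangle}
\norm{U(z,y)U(y,x)-U(z,x)}\leq\norm F\,d(y,z).
\end{equation}

\subsection{Semicircular noise}\label{subsec:noise}

Let $\K=L^2\N\otimes L^2\N$ be the coarse bimodule, with $a'(a\otimes b)b'=a'a\otimes bb'$. Let $H$ be a real Hilbert space and $\cH=H\otimes\K$. A vector in $\cH$ is \emph{real} if it is fixed by the conjugation $\J(h\otimes a\otimes b)=h\otimes b^*\otimes a^*$. It is \emph{bounded} if $a\otimes b\mapsto a\xi b$ extends to a bounded operator $\K\to\cH$, whose norm we denote by $\bn\xi$. For bounded $\xi,\xi'$ we define $\langle\xi|\xi'\rangle\in\N$ by
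\begin{equation}\label{eq:inner}
\tau(b^*\langle\xi|\xi'\rangle b')=\langle\xi b,\xi'b'\rangle,\qquad b,b'\in\N .
\end{equation}

We use the operator-valued semicircular construction of \cite{Shl99}. Let $\mathsf S(H)$ be Voiculescu's free Gaussian algebra. The $L^2$-space of $\mathsf S(\N,\cH)=\N*\mathsf S(H)$ is the Fock space $L^2\N\oplus\bigoplus_{n\geq1}\cH^{\otimes_\N n}$. A bounded vector has a left creation operator $\ell(\xi)$, and $s(\xi)=\ell(\xi)+\ell(\J\xi)^*$ belongs to $\mathsf S(\N,\cH)$. We have $s(\xi)\hat1=\xi$ and $s(a\xi b)=as(\xi)b$. For real $\xi,\xi'$ we have $E_\N(s(\xi)s(\xi'))=\langle\xi|\xi'\rangle$. By \eqref{eq:inner},
\begin{equation}\label{eq:flatness}
\ell(\xi)^*a\,\ell(\xi)=\langle\xi|a\xi\rangle\leq\bn\xi^2\,\tau(a),\qquad a\in\N_+ .
\end{equation}
In particular $\norm{s(\xi)}\leq2\bn\xi$.

Given a graded connection, we take $\mathcal V=T^*\HH\oplus\R$ and
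\[
\cH=L^2(\HH;\mathcal V\otimes\K).
\]
For $u\in\G$ of degree $\gamma$, let $\beta_u$ be the unitary on $\cH$ induced by the bundle map that sends $\omega\otimes a\otimes b$ in the fiber over $y$ to
\[
\gamma_*\omega\otimes u\,a\,c_\gamma(y)^*\otimes c_\gamma(y)\,b\,u^*
\]
in the fiber over $\gamma y$. Then $\beta$ is a representation of $\G$ that commutes with $\J$. It satisfies $\beta_u(a\xi b)=uau^*\beta_u(\xi)ubu^*$, and $\beta_u\xi=u\xi u^*$ for $u\in\U(\N)$.

\begin{lemma}\label{lem:extension}
The grading of $\P$ extends to $\tilde\P=\P*L\F_\infty$ in such a way that the neutral part is $\tilde\N=\mathsf S(\N,\cH)$ and $us(\xi)u^*=s(\beta_u\xi)$ for $u\in\G$ and bounded $\xi\in\cH$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be a fundamental domain for $\Gamma$ and $H_0=L^2(\mathcal F;\mathcal V)$, and realize $L\F_\infty$ as $\mathsf S(H_0)$. Choose $u_\gamma\in\G$ of degree $\gamma$, with $u_e=1$. Note that $\tau(u_\gamma^*au_{\gamma'})=0$ for $a\in\N$ unless $\gamma=\gamma'$ and $\tau(a)\neq0$. By considering reduced words, we see that $\N$ and the algebras $u_\gamma\mathsf S(H_0)u_\gamma^*$ are free, and that the algebra $\tilde\N$ they generate is orthogonal to $u_\gamma$ for $\gamma\neq e$. Since $\G$ normalizes $\tilde\N$, the group $\U(\tilde\N)\G$ defines a grading.

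We have $\cH=\bigoplus_\gamma\beta_{u_\gamma}(H_0\otimes\K)$. So we can identify $\tilde\N$ with $\mathsf S(\N,\cH)$ by sending $u_\gamma s(h)u_\gamma^*$ to $s(\beta_{u_\gamma}(h\otimes1\otimes1))$. The stated formula holds for these vectors, because $uu_\gamma\in\U(\N)u_{(\deg u)\gamma}$. It extends to all bounded vectors by bimodularity and $L^2$-continuity.
\end{proof}

\section{Main technical lemmas}\label{sec:tech}

\subsection{A martingale inequality}

The first lemma is a discrete form of the operator-norm inequality for free stochastic integrals of Biane and Speicher \cite{BS98}. We prove it by completing a square, as in \cite{Leh99}.

\begin{lemma}\label{lem:mart}
Let $\N_k=\mathsf S(\N_{k-1},\cH_k)$ for $1\leq k\leq n$, and let $\xi_k,\xi_k'\in\cH_k$ be real bounded vectors with $\bn{\xi_k},\bn{\xi'_k}\leq1$. Then
\[
\Big\lVert\sum_{k=1}^ns(\xi_k)\Big\rVert\leq C\sqrt n,\qquad
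\Big\lVert\sum_{k=1}^n\big(s(\xi_k)s(\xi_k')-\langle\xi_k|\xi_k'\rangle\big)\Big\rVert\leq C\sqrt n .
\]
\end{lemma}

\begin{proof}
Fix $w\in\C$ with $|w|=1$, and let $X_k$ be the real part of $w$ times the $k$-th term of one of the two sums. It suffices to bound $\sum X_k$ from above. Write $\ell=\ell(\xi_k)$ and $\ell'=\ell(\xi_k')$. On $L^2\N_k$ we have $X_k=L+L^*+Q$, where $L=(\Re w)\ell$ and $Q=0$ for the first sum, while
\[
L=\tfrac12(w\ell\ell'+\bar w\ell'\ell),\qquad Q=\Re(w\ell\ell'^*)\leq\tfrac12(\ell\ell^*+\ell'\ell'^*)
\]
for the second. In both cases $L^*$ and $Q$ vanish on $L^2\N_{k-1}$, and $L^*aL\leq\tau(a)$ for positive $a\in\N_{k-1}$ by \eqref{eq:flatness}.

Put $g=1/(2\sqrt n)$. Suppose that $B\in\N_{k-1}$ is positive and invertible with $\tau(B^{-1})\leq g$. We claim that $B'=B-X_k+3g$ has the same properties. By \eqref{eq:flatness} we have $\norm{B^{-1/2}\ell}^2\leq g$, so $\ell\ell^*\leq gB$, and likewise for $\ell'$. Hence $\tilde B=B-Q\geq B/2$. With $Y=\tilde B^{1/2}-\tilde B^{-1/2}L$ we get
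\[
Y^*Y=B-X_k+L^*\tilde B^{-1}L\leq B'-g .
\]
Thus $B'$ is positive and invertible, and $\norm{B'^{-1/2}Y^*}\leq1$. Moreover $\tilde B^{-1}\hat1=B^{-1}\hat1\in L^2\N_{k-1}$, so that $Y^*\tilde B^{-1/2}\hat1=\hat1$. It follows that
\[
\tau(B'^{-1})=\norm{B'^{-1/2}Y^*\tilde B^{-1/2}\hat1}^2\leq\norm{\tilde B^{-1/2}\hat1}^2=\tau(B^{-1}),
\]
which proves the claim. Starting from $B=1/g$, we obtain $\sum_kX_k\leq1/g+3ng$.
\end{proof}

\subsection{Almost harmonic forms}

\begin{notation}\label{not:param}
For the rest of this section, $A$ is a traceless graded connection with $\norm F\leq2\eps$, where $\eps>0$ is smaller than a suitable universal constant. We define $\delta,\sigma,\eta$ by
\[
\eps=\delta^{48},\qquad\sigma=\delta^{44},\qquad\eta=\delta^{12}.
\]
\end{notation}

For $h\in\N$, let $\iota(h)$ act on $\K$ by $\iota(h)(a\otimes b)=a\otimes hb-ah\otimes b$. Then $\nabla=d+\iota(A)$ is a unitary connection on $\HH\times\K$. Its curvature is $\iota(F)$, and its parallel transport from $x$ to $y$ is $a\otimes b\mapsto aU(x,y)\otimes U(y,x)b$. We couple it with the Levi-Civita connection. Write vectors of $\cH$ as pairs $z=(\phi,u)$ of a $\K$-valued $1$-form and a $\K$-valued function. In an orthonormal frame, define
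\[
\D(\phi,u)=(\curl\phi+\nabla u,\,-\dv\phi),\qquad
\mathbf q(\phi,u)=\Big(\big(\textstyle\sum_j\iota(F_{ij})\phi_j\big)_i,\,0\Big).
\]
For $x\in\HH$, let $\D_x$ be defined like $\D$, but with the flat connection $A-a_x$. Writing $a=\iota(a_x)$, we have
\[
\D=\D_x+\mathbf a_x,\qquad \mathbf a_x(\phi,u)=(a\times\phi+au,\,-a\cdot\phi),\qquad\norm{\mathbf a_x}\leq C\eps .
\]
The operator $\D_x$ is gauge equivalent to an amplification of a Dirac operator on the complete manifold $\HH$. Hence $\D$ is essentially self-adjoint on compactly supported smooth sections. The operator $\mathbf q$ is bounded and self-adjoint. Both commute with the bimodule actions and with $\J$, and by \eqref{eq:Uequiv} also with every $\beta_u$.

For $z\in\dom\D$ put
\[
\nu(z)=\big(\norm z\norm{\D z}+\norm{\D z}^2+\eps\norm z^2\big)^{1/2}.
\]
The next lemma improves the trivial bounds for $\mathbf a_x$ and $\mathbf q$ when $\D z$ and $\D z'$ are small.

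\begin{lemma}\label{lem:bilinear}
For all $x\in\HH$ and $z,z'\in\dom\D$,
\[
|\langle z,\mathbf a_xz'\rangle|+|\langle z,\mathbf qz'\rangle|\leq C\eps\big(\nu(z)\norm{z'}+\norm z\nu(z')\big).
\]
\end{lemma}

\begin{proof}
We may assume that $z=(\phi,u)$ and $z'=(\phi',u')$ are smooth with compact support. The subscripts $\mathrm n$ and $\mathrm t$ denote components normal and tangential to the spheres around $x$. Put $\norm{D\phi}^2=\norm{\curl\phi}^2+\norm{\dv\phi}^2$. We first show that
\begin{equation}\label{eq:small}
\norm u+\norm{D\phi}+\norm{\phi_{\mathrm n}}+\norm{(\nabla\phi)_{\mathrm{tt}}}\leq C\nu(z).
\end{equation}

Since $\dv\partial_r=2\coth r\geq2$, integration by parts along rays gives the Hardy inequality $\norm w\leq\norm{\nabla_{\partial_r}w}$ for $w=u$ and for $w=\phi_{\mathrm t}$. Also $|\langle\curl\phi,\nabla u\rangle|\leq C\eps\norm\phi\norm u\leq C\eps\norm\phi\norm{\nabla u}$. Expanding $\norm{\D z}^2$ therefore gives
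\[
\norm u+\norm{D\phi}\leq C(\norm{\D z}+\eps\norm z).
\]

Next, following \cite{DX84}, consider the symmetric tensor $T_{ij}=\Re\langle\phi_i,\phi_j\rangle-\frac12|\phi|^2\delta_{ij}$. Summing over repeated indices,
\[
\nabla_iT_{ij}=\Re\langle\dv\phi,\phi_j\rangle+\Re\langle\phi_i,\nabla_i\phi_j-\nabla_j\phi_i\rangle .
\]
The vector field $V=\tanh r\,\partial_r$ satisfies $\nabla_iV_j=\delta_{ij}-V_iV_j$, and so
\[
-T_{ij}\nabla_iV_j=\tanh^2r\,|\phi_{\mathrm n}|^2+\tfrac12(1-\tanh^2r)|\phi|^2\geq\tfrac12|\phi_{\mathrm n}|^2 .
\]
Integrating by parts, we obtain $\norm{\phi_{\mathrm n}}^2\leq C\norm\phi\norm{D\phi}$.

Finally, the Ricci curvature of $\HH$ is $-2$, so Bochner's formula gives
\begin{equation}\label{eq:bochner}
\norm{\nabla\phi}^2\leq2\norm\phi^2+\norm{D\phi}^2+C\eps\norm\phi^2 .
\end{equation}
One of the two mixed blocks of $\nabla\phi$ is $\nabla_{\partial_r}\phi_{\mathrm t}$, which has norm at least $\norm{\phi_{\mathrm t}}$. The other differs from it by components of $\curl\phi$. Together they contribute at least $2\norm{\phi_{\mathrm t}}^2-2\norm\phi\norm{D\phi}$ to the left side of \eqref{eq:bochner}. Hence
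\[
\norm{(\nabla\phi)_{\mathrm{tt}}}^2\leq2\norm{\phi_{\mathrm n}}^2+2\norm\phi\norm{D\phi}+\norm{D\phi}^2+C\eps\norm\phi^2,
\]
and \eqref{eq:small} follows.

The form $a=\iota(a_x)$ is tangential, and the triple product of three tangential vectors vanishes. So every term of $\langle z,\mathbf a_xz'\rangle$ contains one of $u,u',\phi_{\mathrm n},\phi'_{\mathrm n}$. This gives the bound for $\mathbf a_x$.

By \eqref{eq:radial}, $\iota(F_{ij})=\nabla_ia_j-\nabla_ja_i-[a_i,a_j]$. The commutator contributes $O(\eps^2\norm z\norm{z'})$ to $\langle z,\mathbf qz'\rangle$, which is within the required bound. For the first term,
\[
\int\langle\phi_i,(\nabla_ia_j)\phi'_j\rangle=-\int\langle\dv\phi,a_j\phi'_j\rangle-\int\langle\phi_i,a_j\nabla_i\phi'_j\rangle .
\]
Only tangential indices $j$ occur on the right. Separating normal and tangential $i$, we bound this expression by
\[
C\eps\big(\norm{D\phi}\norm{\phi'}+\norm{\phi_{\mathrm n}}\norm{\nabla\phi'}+\norm\phi\norm{(\nabla\phi')_{\mathrm{tt}}}\big).
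\]
Now apply \eqref{eq:small} and \eqref{eq:bochner}. The term $\nabla_ja_i$ is treated in the same way, with $z$ and $z'$ exchanged.
\end{proof}

\subsection{Spherical means of the curvature}

Put $\rho(r)=r\coth r-1$ and $f=\rho'$. Then $0\leq\rho\leq r$, the function $f$ increases from $0$ to $1$, and
\begin{equation}\label{eq:rho}
\rho''=\frac{2\rho}{\sinh^2r},\qquad \rho''+2\coth r\,\rho'=2 .
\end{equation}
We will twice use the following formula in spherical coordinates $(r,\vartheta,\varphi)$, with orthonormal frame $(e_r,e_\vartheta,e_\varphi)$:
\begin{equation}\label{eq:rot}
\curl\Big(\frac{p(r)}{\sinh r}\sin\vartheta\,e_\varphi\Big)=\frac{2p}{\sinh^2r}\cos\vartheta\,e_r-\frac{p'}{\sinh r}\sin\vartheta\,e_\vartheta .
\end{equation}
It follows by differentiating the $1$-form $p\sin^2\vartheta\,d\varphi$. Note that $\cos\vartheta\,e_r-\sin\vartheta\,e_\vartheta$ is the radially parallel extension of the unit vector along the axis.

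Let $v=*F$. For a unit vector $\omega\in T_x\HH$ and $y=\exp_x(r\omega)$, let $\tilde v\in T_x\HH\otimes\N$ be obtained by transporting $v(y)$ to $x$ with the Levi-Civita connection and conjugating by $U(x,y)$. With $d\omega$ the uniform probability measure on the unit sphere, put
\[
N_r(x)=\int\omega\,(\omega\cdot\tilde v)\,d\omega,\qquad T_r(x)=\int\tilde v\,d\omega-N_r(x),\qquad W_r(x)=\int\omega\times\tilde v\,d\omega .
\]
These are smooth equivariant skew-adjoint vector fields of trace zero and norm $O(\eps)$.

\begin{lemma}\label{lem:means}
Uniformly in $r>0$,
\[
N_r=\tfrac12f'(r)\,v+\curl_Ab_r+O(\eps^2),\qquad T_r=\frac{f(r)}{\sinh r}\,v+\curl_Ab'_r+O(\eps^2).
\]
Here each of $b_r,b'_r$ has the form $\int_0^rk(r,t)W_t\,dt$ for a real continuous kernel with $\int_0^r|k(r,t)|\,dt\leq C$.
\end{lemma}

\begin{proof}
By the Bianchi identity and \eqref{eq:radial}, the divergence of $v$ for the flat connection $A-a_x$ is $O(\eps^2)$. Write this divergence in polar coordinates around $x$, multiply by $\omega$ and integrate over the sphere. With primes denoting $r$-derivatives, this gives
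\begin{equation}\label{eq:ode1}
(\sinh^2r\,N_r)'=\sinh r\,T_r+O(\eps^2\sinh^2r).
\end{equation}
Next let $p\in C_c^\infty(0,\infty)$. We have
\[
\int p(r)\sinh r\,W_r(x)\,dr=\frac1{4\pi}\int_\HH\frac{p(r)}{\sinh r}\,\omega\times\tilde v\,dy .
\]
For fixed $y$, the integrand as a function of $x$ is a combination of fields as in \eqref{eq:rot}, centered at $y$ and conjugated by $U(x,y)$. The covariant derivative of $U(x,y)$ in $x$ is $a_y(x)U(x,y)=O(\eps)$. Hence
\[
\int p\sinh r\,\curl_AW_r\,dr=\int(2pN_r+p'\sinh r\,T_r)\,dr+O(\eps^2)\int|p|\sinh r\,dr .
\]
Since $p$ is arbitrary,
\begin{equation}\label{eq:ode2}
(\sinh r\,T_r)'=2N_r-\sinh r\,\curl_AW_r+O(\eps^2\sinh r).
\end{equation}

We solve this system by variation of constants. Put
\[
P_r=N_r+\cosh r\,T_r,\qquad Q_r=f\sinh^2r\,N_r-\rho\sinh r\,T_r .
\]
Then $P_0=v$ and $Q_0=0$, and \eqref{eq:rho}, \eqref{eq:ode1}, \eqref{eq:ode2} give
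\[
P_r'=-\cosh r\,\curl_AW_r+O(\eps^2\cosh r),\qquad Q_r'=\rho\sinh r\,\curl_AW_r+O(\eps^2\sinh^2r).
\]
Since $\rho+f\sinh r\cosh r=\sinh^2r$, we have
\[
N_r=\frac{\rho P_r+\coth r\,Q_r}{\sinh^2r},\qquad T_r=\frac{fP_r}{\sinh r}-\frac{Q_r}{\sinh^3r}.
\]
The lemma follows by integration, using $\rho\leq\sinh r$, $f\leq1$ and $\int_0^r\sinh^2t\,dt\leq C\sinh^2r\tanh r$.
\end{proof}

\subsection{Wave packets}

Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For $X\in T_x\HH$, the function $h_X(\exp_x r\omega)=f(r)\,X\cdot\omega$ is minus the derivative of $\rho(d(x,\cdot))$ with respect to $x$ in the direction $X$. It is smooth, and it is harmonic by \eqref{eq:rho}. Define
\[
\psi_X=\sqrt\sigma\,\chi(\sigma r)\,dh_X,\qquad \xi_X(y)=\psi_X(y)\otimes U(x,y)\otimes U(y,x).
\]
Up to the factor $\sqrt\sigma\chi(\sigma r)$, the map $X\mapsto\psi_X(y)$ is parallel transport followed by multiplication by $f'$ in the radial direction and by $f/\sinh r$ in the tangential directions. This kernel is smooth and symmetric in $x$ and $y$.

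The vector $\xi_X\in\cH$ is real and bounded, and it depends smoothly on $X$ for $\bn\cdot$. By \eqref{eq:Uequiv},
\begin{equation}\label{eq:xiequiv}
\xi_{\gamma X}=\beta_{c_\gamma(x)}\xi_X .
\end{equation}
We regard $\xi$ as an $\cH$-valued $1$-form in the variable $x$, and form $d_A\xi$ using the bimodule structure of $\cH$.

\begin{lemma}\label{lem:packet}
Let $X,Y\in T_x\HH$ be unit vectors.
\begin{enumerate}
\item $\langle\xi_X|\xi_Y\rangle$ is a scalar, symmetric in $X$ and $Y$. Moreover $\bn{\xi_X}\leq C$ and $\bn{d_A\xi(X,Y)}\leq C\sigma$.
\item If $z=\xi_Xb$ with $\norm b_2\leq1$, then $\norm{\D_x^kz}\leq C\sigma^k$ for $k=0,1,2$.
\item There are $\kappa\in[1,2\pi]$, depending only on $\sigma$, and a smooth equivariant skew-adjoint $1$-form $b_0$ with $\tau(b_0)=0$ and $\norm{b_0}\leq C\eps$, such that
\[
\langle\xi_X|\mathbf q\xi_Y\rangle=\kappa\sigma F(X,Y)+d_Ab_0(X,Y)+O(\eps^2).
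\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\psi_X|\leq C\sqrt\sigma e^{-r}$ on $\{r\leq2/\sigma\}$, so $\norm{\psi_X}_{L^2}\leq C$. Take $X$ as the polar axis. Since $h_X$ is harmonic, $\dv\psi_X=\sigma^{3/2}\chi'(\sigma r)f'\cos\vartheta$. The field $\curl\psi_X$ is of the type differentiated in \eqref{eq:rot}, with $p=-\sigma^{3/2}\chi'(\sigma r)f$. Both are supported in $\{1/\sigma\leq r\leq2/\sigma\}$, where $f'$ and $f''$ are $O(re^{-2r})$. They are bounded by $C\sigma^{3/2}e^{-r}$ and so have $L^2$-norm $O(\sigma)$. By \eqref{eq:rot}, $\curl\curl\psi_X$ and $\nabla\dv\psi_X$ have $L^2$-norm $O(\sigma^2)$. The section $y\mapsto U(x,y)\otimes U(y,x)b$ is parallel for $A-a_x$, so this proves (2).

We have $\langle\xi_X|\xi_Y\rangle=\langle\psi_X,\psi_Y\rangle$ and $\bn{\xi_X}=\norm{\psi_X}_{L^2}$. By symmetry of the kernel, its exterior derivative in $x$ obeys the same pointwise bound as its exterior derivative in $y$. The covariant derivative of $U(x,y)$ in $x$ is $O(\eps)$. Hence $\bn{d_A\xi(X,Y)}\leq C(\sigma+\eps)$, which proves (1).

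Since $\tau(F)=0$,
\[
\langle\xi_X|\mathbf q\xi_Y\rangle=\int_\HH U(x,y)\,F(\psi_X(y),\psi_Y(y))\,U(y,x)\,dy .
\]
The vector $\psi_X\times\psi_Y$ is the parallel transport of $X\times Y$, multiplied by $\sigma\chi^2f^2/\sinh^2r$ in the radial direction and by $\sigma\chi^2ff'/\sinh r$ in the tangential directions. So the $2$-form above corresponds to the vector field
\[
4\pi\sigma\int_0^\infty\chi(\sigma r)^2\big(f^2N_r+ff'\sinh r\,T_r\big)\,dr .
\]
The total mass of the weights in this integral is $O(1)$. Lemma \ref{lem:means} now gives (3) with $\kappa=6\pi\int\chi(\sigma r)^2f^2f'\,dr$, which lies between $2\pi f(1/\sigma)^3$ and $2\pi$.
\end{proof}

Let $\Pi=\eta^2(\D^2+\eta^2)^{-1}$. Compressing $\mathbf q$ by $\Pi$ makes its norm much smaller, but hardly changes its matrix coefficients on the wave packets.

\begin{lemma}\label{lem:cutoff}
We have $\norm{\Pi\mathbf q\Pi}\leq C\eps\eta^{1/2}$, and for unit vectors $X,Y\in T_x\HH$,
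\[
\norm{\langle\xi_X|\Pi\mathbf q\Pi\xi_Y\rangle-\langle\xi_X|\mathbf q\xi_Y\rangle}\leq C\eps^2\eta^{-1/4}.
\]
\end{lemma}

\begin{proof}
For a unit vector $w$ we have $\nu(\Pi w)\leq C\eta^{1/2}$, so the first bound follows from Lemma \ref{lem:bilinear}.

Let $z=\xi_Xb$ with $\norm b_2\leq1$. By Lemma \ref{lem:packet}(2) and $\eps\leq\sigma$, we have $\norm z\leq C$, $\nu(z)\leq C\sigma^{1/2}$ and $\norm{\D\D_xz}\leq C\sigma^2$. Write
\[
(1-\Pi)z=z_1+z_2,\qquad z_1=(\D^2+\eta^2)^{-1}\D\D_xz,\qquad z_2=\D(\D^2+\eta^2)^{-1}\mathbf a_xz .
\]
Then $\norm{z_1}+\norm{\D z_1}\leq C\sigma^2\eta^{-2}\leq C\eps$ and $\norm{\D z_2}\leq C\eps$. To estimate $z_2$, take a unit vector $w$ and put $w'=\D(\D^2+\eta^2)^{-1}w$. Then $\norm{w'}\leq\eta^{-1}$ and $\norm{\D w'}\leq1$, so $\nu(w')\leq C\eta^{-1/2}$. By Lemma \ref{lem:bilinear},
\[
|\langle w,z_2\rangle|=|\langle w',\mathbf a_xz\rangle|\leq C\eps(\eta^{-1/2}+\eta^{-1}\sigma^{1/2})\leq C\eps\eta^{-1/2}.
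\]
We conclude that
\[
\norm{(1-\Pi)z}\leq C\eps\eta^{-1/2},\qquad\nu((1-\Pi)z)\leq C\eps\eta^{-1/4}.
\]
The same holds for $z'=\xi_Yb'$ with $\norm{b'}_2\leq1$. Since $\nu(\Pi z)\leq\nu(z)$, a further application of Lemma \ref{lem:bilinear} gives
\[
|\langle(1-\Pi)z,\mathbf qz'\rangle|+|\langle\Pi z,\mathbf q(1-\Pi)z'\rangle|\leq C\eps^2(\eta^{-1/4}+\eta^{-1/2}\sigma^{1/2})\leq C\eps^2\eta^{-1/4}.
\]
In view of \eqref{eq:inner}, this is the second bound.
\end{proof}

\section{On almost flat connections}\label{sec:flat}

We first construct a single increment. We keep Notation \ref{not:param}, and $\tilde\N$ is the algebra from Lemma \ref{lem:extension}.

\begin{proposition}\label{prop:step}
There is a number $\lambda$, depending only on $\eps$ and satisfying $C^{-1}\leq\lambda\delta^{10}\leq C$, for which the following holds. For every traceless graded connection with $\norm F\leq2\eps$, there are smooth equivariant skew-adjoint $1$-forms $b$ and $\theta$ of trace zero, with values in $\N$ and $\tilde\N$ respectively, such that
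\begin{enumerate}
\item $\theta=is(\zeta)$ and $d_A\theta=is(\zeta')$, where $\zeta$ and $\zeta'$ take real bounded values, with $\bn\zeta\leq C$ and $\bn{\zeta'}\leq C\sigma$ on unit vectors;
\item $\norm b\leq C\lambda\delta^4$;
\item $\norm{E_\N(\theta\wedge\theta)+d_Ab+\lambda F}\leq C\lambda\delta\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:cutoff} there is a universal $c>0$ such that, with $\mu=c\,\eps^{-1}\eta^{-1/2}$, the operator $S=\mu\Pi\mathbf q\Pi$ has norm at most $1$. Put
\[
\zeta_X=(1+S)^{1/2}\xi_X,\qquad\theta(X)=is(\zeta_X).
\]
The operator $(1+S)^{1/2}$ is a bimodule map that commutes with $\J$ and $\beta$. Hence $\theta$ is smooth and skew-adjoint, and it is equivariant by \eqref{eq:xiequiv} and Lemma \ref{lem:extension}. Part (1) follows from Lemma \ref{lem:packet}(1), with $\zeta'=(1+S)^{1/2}d_A\xi$.

Since $\langle\xi_X|\xi_Y\rangle$ is symmetric, Lemmas \ref{lem:packet}(3) and \ref{lem:cutoff} give
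\begin{align*}
E_\N([\theta(X),\theta(Y)])&=-\langle\xi_X|S\xi_Y\rangle+\langle\xi_Y|S\xi_X\rangle\\
&=-2\mu\kappa\sigma F(X,Y)-2\mu\,d_Ab_0(X,Y)+O(\mu\eps^2\eta^{-1/4}).
\end{align*}
Take $\lambda=2\mu\kappa\sigma=2c\kappa\delta^{-10}$ and $b=2\mu b_0$. Then $\norm b\leq C\delta^{-6}$ and $\mu\eps^2\eta^{-1/4}=c\,\eps\delta^{-9}$, which proves (2) and (3).
\end{proof}

\begin{theorem}\label{thm:flat}
There is a universal $\eps_0>0$ with the following property. Let $\Gamma\leq\PSL_2(\C)$ be discrete and torsion-free, let $\P$ be a $\Gamma$-graded algebra, and let $A$ be a traceless graded connection with $\norm F\leq\eps$, where $0<\eps\leq\eps_0$. Fix $o\in\HH$. Then there is a homomorphism $\pi\colon\Gamma\to\U(\P*L\F_\infty)$ such that $\tau(\pi(\gamma))=0$ for $\gamma\neq e$ and
\[
\norm{\pi(\gamma)-U(o,\gamma o)c_\gamma(o)}\leq C\eps^{1/12}d(o,\gamma o),\qquad\gamma\in\Gamma .
\]
In particular, $L\Gamma$ embeds into $\P*L\F_\infty$.
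\end{theorem}

\begin{proof}
We first show that, after finitely many extensions as in Lemma \ref{lem:extension}, there is a traceless graded connection $A'$ with the same maps $c_\gamma$ such that
\begin{equation}\label{eq:half}
\norm{F_{A'}}\leq\eps/2,\qquad\norm{A'-A}\leq C\eps^{1/12}.
\end{equation}

Let $n$ be large, put $t=1/(n\lambda)$, and let $A_0=A$. Suppose that $A_k$ has been defined in a graded algebra with neutral part $\N_k$, and that its curvature $F_k$ is traceless with $\norm{F_k}\leq2\eps$. Let $b_k$, $\theta_k$ and $\N_{k+1}=\tilde\N_k$ be given by Proposition \ref{prop:step}, and put
\[
A_{k+1}=A_k+\sqrt t\,\theta_k+t\,b_k .
\]
This graded connection is traceless, because $\theta_k$ and $b_k$ have trace zero. Its curvature is
\[
F_{k+1}=\Big(1-\frac1n\Big)F_k+\sqrt t\,d_{A_k}\theta_k+t\big(\theta_k\wedge\theta_k-E_{\N_k}(\theta_k\wedge\theta_k)\big)+R_k .
\]
The remainder $R_k$ is the sum of $t$ times the expression in Proposition \ref{prop:step}(3) and of $t^{3/2}(\theta_k\wedge b_k+b_k\wedge\theta_k)+t^2b_k\wedge b_k$. So $\norm{R_k}\leq C\delta\eps/n+C_\eps n^{-3/2}$, where $C_\eps$ depends only on $\eps$.

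We solve this recursion and evaluate it on a fixed pair of unit tangent vectors. The second and third terms produce sums as in Lemma \ref{lem:mart}, with scalar weights in $[0,1]$. Since $\sigma\sqrt{nt}\leq C\sigma\delta^5=C\delta\eps$, we obtain for $k<n$
\[
\norm{F_{k+1}}\leq\Big(1-\frac1n\Big)^{k+1}\eps+C\delta\eps+C_\eps n^{-1/2}.
\]
Choose $\eps_0$ so small, and then $n$ so large, that the last two terms add up to at most $\eps/10$. Then $\norm{F_{k+1}}\leq2\eps$, so the construction continues up to $A_n$, and $\norm{F_n}\leq\eps/2$. By Lemma \ref{lem:mart} again,
\[
\norm{A_n-A}\leq C\sqrt{nt}+Cnt\lambda\delta^4\leq C\delta^4 .
\]
This proves \eqref{eq:half} with $A'=A_n$.

Iterating \eqref{eq:half}, we obtain graded connections $A^{(j)}$ with curvature at most $2^{-j}\eps$ and with $\sum_j\norm{A^{(j+1)}-A^{(j)}}\leq C\eps^{1/12}$. They all lie in the inductive limit of the extensions, which is a graded algebra isomorphic to $\P*L\F_\infty$. Their parallel transports converge in norm to neutral unitaries $U_\infty(y,x)$, and
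\[
\norm{U_\infty(y,x)-U(y,x)}\leq C\eps^{1/12}d(x,y).
\]
The limit satisfies \eqref{eq:Uequiv}, and $U_\infty(z,y)U_\infty(y,x)=U_\infty(z,x)$ by \eqref{eq:triangle}. Put $\pi(\gamma)=U_\infty(o,\gamma o)c_\gamma(o)$. Then
\[
\pi(\gamma)\pi(\gamma')=U_\infty(o,\gamma o)U_\infty(\gamma o,\gamma\gamma'o)c_\gamma(\gamma'o)c_{\gamma'}(o)=\pi(\gamma\gamma').
\]
Finally, $\pi(\gamma)$ has degree $\gamma$, so its trace vanishes for $\gamma\neq e$.
\end{proof}

\section{Interpolation of flat bundles over surfaces}\label{sec:surf}

In this section $\tilde H\to H$ is a surjection of countable groups whose kernel $K$ is a nonabelian free group. Every nontrivial $k\in K$ is a Haar unitary in the factor $LK$. Hence the principal logarithm satisfies $\norm{\log k}\leq\pi$, $\tau(\log k)=0$ and $\log k^{-1}=-\log k$ for all $k\in K$. We write $k^s=\exp(s\log k)$.

A \emph{contraction} of a loop $V\colon[0,1]\to\U(M_m(LK))$ based at $1$ is a smooth map $\tilde V\colon[0,1]^2\to\U(M_m(LK))$ such that
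\begin{itemize}
\item $\tilde V(\vartheta,s)=1$ if $s\in\{0,1\}$ or $\vartheta$ is near $0$, and $\tilde V(\vartheta,s)=V(s)$ if $\vartheta$ is near $1$;
\item $\tau(\tilde V^{-1}d\tilde V)=0$.
\end{itemize}
The point of the following lemma is that the bound on $\partial_\vartheta\tilde V$ does not depend on $n$. Its proof uses the displacement trick of \cite{BIP08}.

\begin{lemma}\label{lem:loop}
For every $n$ there are $m$ and $C_n$ with the following property. If $k_1,\dots,k_n\in K$ satisfy $k_1\cdots k_n=1$, then the loop $k_1^s\cdots k_n^s\oplus1_{m-1}$ has a contraction with $\norm{\partial_\vartheta\tilde V}\leq C$ and $\norm{\tilde V}_{C^2}\leq C_n$.
\end{lemma}

\begin{proof}
First let $n=3$. Let $\mathsf B$ be the $\ell^\infty$-product of the factors $LK$, with one factor for each possible rank of $K$ and each triple with product $1$. The given loops combine to one norm-smooth loop in $\U(\mathsf B)$. By Bott periodicity, its stable homotopy class is an element of $K_0(\mathsf B)$. The value of the trace of a coordinate on this element is, up to sign, the winding number $\frac1{2\pi i}\int\tau(V^{-1}dV)$ of that coordinate, which is zero. Projections over $\mathsf B$ with the same trace in every coordinate are equivalent, so the class vanishes. The loop is therefore null-homotopic in $\U(M_{m_0}(\mathsf B))$ for some $m_0$.

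Choose the homotopy smooth, and independent of $\vartheta$ near $\vartheta=0,1$. The center-valued trace of $\tilde V^{-1}d\tilde V$ is a closed $1$-form whose pullback to the boundary of the square is zero. It has a primitive vanishing near $\vartheta=0,1$ and on $s=0,1$. Multiplying $\tilde V$ by a suitable exponential of this primitive, we may assume that the form is zero. The coordinates of $\tilde V$ are then contractions with a universal $C^2$-bound.

For general $n$, put $l_j=k_1\cdots k_j$, with $l_0=1$, and $V_j(s)=l_{j-1}^sk_j^sl_j^{-s}\oplus1_{m_0-1}$. Each $V_j$ has a contraction $\tilde V_j$ as above. Let $D_j=V_1\cdots V_j$ and $D=\diag(1,D_1,\dots,D_n)$, and note that $D_n(s)=k_1^s\cdots k_n^s\oplus1_{m_0-1}$. If $w$ is the appropriate cyclic permutation of the $n+1$ blocks, then
\[
D^{-1}wDw^{-1}=\diag(D_n,V_1^{-1},\dots,V_n^{-1}).
\]
Choose a smooth path $w_\vartheta$ of scalar unitary matrices from $1$ to $w$, constant near its endpoints and with universally bounded first and second derivatives. Then
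\[
\tilde V(\vartheta,s)=D(s)^{-1}w_\vartheta D(s)w_\vartheta^{-1}\diag\big(1,\tilde V_1(\vartheta,s),\dots,\tilde V_n(\vartheta,s)\big)
\]
is the required contraction, with $m=(n+1)m_0$.
\end{proof}

Suppose that a manifold carries a principal $H$-bundle. A \emph{graded bundle of rank $m$} over it is a lift of this bundle to the structure group $\U(M_m(LK))\tilde H$ from \eqref{eq:example}. Graded bundles over the same $H$-bundle have direct sums, formed with block diagonal transition functions. A lift to $\tilde H$ defines a flat graded bundle of rank one.

\begin{proposition}\label{prop:interp}
Let $S$ be a closed oriented hyperbolic surface of genus $g$. There are $m$ and $C_S$, depending only on $S$, such that the following holds. Let $Y\to S$ be any covering, and let $E_0,E_1$ be two lifts to $\tilde H$ of the same $H$-bundle over $Y$. Then there is a graded bundle of rank $m$ over $Y\times[0,1]$ with a connection such that
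\begin{enumerate}
\item it is the flat bundle $E_0^{\oplus m}$ near $Y\times\{0\}$ and the flat bundle $E_1^{\oplus m}$ near $Y\times\{1\}$;
\item $\tau(F)=0$ and $\norm F\leq C_S$;
\item the restriction of $F$ to each slice $Y\times\{s\}$ has norm at most $C/g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $m$ be given by Lemma \ref{lem:loop} for $n=4g$. It suffices to join $E_0\oplus E$ to $E_1\oplus E$, where $E$ is any flat graded bundle of rank $m-1$. We can then exchange the $m$ summands one at a time and concatenate.

Choose $p\in S$ and $2g$ arcs from $p$ to $p$ that cut $S$ into a polygon. On $S\setminus\{p\}$ choose closed $1$-forms supported in disjoint strips around these arcs, each with integral one across its strip. We may assume that there is a disc around $p$, with polar coordinates $r\leq3$ and $\vartheta\in\R/\mathbb Z$, on which these forms are functions of $\vartheta$ times $d\vartheta$ and vanish near $\vartheta=0$. The area of $S$ is $4\pi(g-1)>g$. By Moser's theorem on area forms, we may move these data by a diffeomorphism so that the hyperbolic area form is $g\,dr\wedge d\vartheta$ on the annulus $1\leq r\leq2$.

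Lift everything to $Y$, and let $Y^\circ$ be the complement of the preimage of $p$. Identify $E_0$ and $E_1$ over each lifted polygon, compatibly with the $H$-bundle. Across each lifted arc, their transition elements then differ by an element of $K$. Consequently, as a flat graded bundle over $Y^\circ$, $E_1$ is isomorphic to $E_0$ with the connection $\nabla^{E_0}+B$. Here $B$ vanishes outside the strips, and on each strip it is the chosen closed form times the logarithm of an element of $K$. On $Y^\circ\times[0,1]$ we take the connection $(\nabla^{E_0}+sB)\oplus\nabla^E$. Its curvature is $(ds\wedge B)\oplus0$, which is traceless and vanishes on slices.

It remains to fill in the punctures. Trivialize $E_0$ and $E$ by parallel sections over a lifted disc. There the connection form is $Z^{-1}\partial_\vartheta Z\,d\vartheta$, where $Z(\vartheta,s)$ is a product of exponentials of traceless elements, $Z(0,s)=1$, and
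\[
Z(1,s)=k_1^s\cdots k_{4g}^s\oplus1_{m-1}
\]
for some $k_j\in K$. Since $E_1$ extends over the disc, $k_1\cdots k_{4g}=1$. Let $\tilde V$ be the contraction from Lemma \ref{lem:loop}. Then $G=Z^{-1}\tilde V$ is a smooth gauge transformation over the punctured disc. It turns the connection form into the traceless form
\[
\omega=\tilde V^{-1}\partial_\vartheta\tilde V\,d\vartheta+G^{-1}\partial_sG\,ds .
\]
Replace $\omega$ by $\chi_0(r)\omega$, where $\chi_0$ is a fixed smooth function equal to $0$ for $r\leq1$ and to $1$ for $r\geq2$, and extend the bundle over the puncture in this gauge.

The new curvature is traceless and bounded in terms of $S$. On a slice it equals $\chi_0'(r)\tilde V^{-1}\partial_\vartheta\tilde V\,dr\wedge d\vartheta$, which has norm at most $C/g$. On the slices $s=0$ and $s=1$ the form $\omega$ vanishes, so there we recover the flat bundles $E_0\oplus E$ and $E_1\oplus E$. Finally, reparametrize $s$ by a function that is constant near $0$ and $1$.
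\end{proof}

\section{The main theorem}\label{sec:main}

\subsection{Quasi-Fuchsian walls}

Let $\Gamma$ be a torsion-free lattice in $\PSL_2(\C)$. By a \emph{quasi-Fuchsian subgroup} we mean a convex cocompact subgroup $\Sigma\cong\pi_1(S)$, with $S$ a closed oriented surface, whose limit set is a Jordan curve and which preserves both complementary discs. We use two results.
\begin{enumerate}
\item[(a)] Any two distinct points of $\partial\HH$ are separated by the limit set of a quasi-Fuchsian subgroup of $\Gamma$. This is the ubiquity of closed quasi-Fuchsian surfaces, proved in \cite{KM12} for cocompact $\Gamma$ and in \cite{CF19} in general.
\item[(b)] Every finitely generated subgroup of $\Gamma$ is an intersection of finite-index subgroups \cite{Ago13,Wis21}.
\end{enumerate}

Let $\Sigma$ be quasi-Fuchsian, and give $S$ a hyperbolic metric. There is a diffeomorphism $\Sigma\backslash\HH\to S\times\R$ that is $L$-Lipschitz for some $L$. Indeed, identify a compact convex neighborhood of the convex core, with smooth boundary, with $S\times[-1,1]$. Outside it use the nearest-point projection and the distance function, both of which are $1$-Lipschitz. The \emph{wall of width $R$} of $\Sigma$ is the preimage $W\subseteq\HH$ of $S\times[-R,R]$. The group $\Sigma$ acts cocompactly on $W$, and $\HH\setminus W$ has two components, one facing each complementary disc of the limit set.

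\begin{lemma}\label{lem:walls}
There are a finite-index subgroup $\Gamma_0\leq\Gamma$ and $\Gamma_0$-invariant families $\mathcal W_1,\dots,\mathcal W_n$ with the following properties.
\begin{enumerate}
\item Each $\mathcal W_j$ is a locally finite family of disjoint $\Gamma$-translates of the wall $W$ of a single quasi-Fuchsian subgroup $\Sigma$. The stabilizer in $\Gamma_0$ of $\gamma W\in\mathcal W_j$ is $\Gamma_0\cap\gamma\Sigma\gamma^{-1}$.
\item When a connection from Proposition \ref{prop:interp} is transferred to one of these walls by rescaling $[0,1]$ to $[-R,R]$, its curvature has norm at most $\eps_0$ in the metric of $\HH$.
\item Any two distinct points of $\partial\HH$ are separated by the limit set of a wall in $\mathcal W_1\cup\dots\cup\mathcal W_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
No complete geodesic lies in a horoball. Hence there is a compact set $Q\subseteq\HH$ such that every complete geodesic meets $\Gamma Q$. The pairs of endpoints of geodesics meeting $Q$ form a compact set, and being separated by a given Jordan curve is an open condition. By (a), there are quasi-Fuchsian subgroups $\Sigma_1,\dots,\Sigma_l$ such that the $\Gamma$-translates of their limit sets separate any two distinct points of $\partial\HH$.

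Let $L$ be a common Lipschitz constant for their product structures. The curvature in (2) is at most
\[
CL^2\Big(\frac1g+\frac{C_S}R\Big).
\]
Replacing $\Sigma_i$ by a finite-index subgroup, with the lifted product structure, changes neither $L$ nor the limit set. So we may first make all genera large and then choose $R$ large, in such a way that (2) holds for the walls $W_i$ of width $R$.

The set of $\gamma\in\Gamma$ with $\gamma W_i\cap W_i\neq\emptyset$ is a finite union of double cosets of $\Sigma_i$. By (b), there is a finite-index subgroup $\Gamma_i\geq\Sigma_i$ that meets this set only in $\Sigma_i$. Let $\Gamma_0$ be a finite-index normal subgroup of $\Gamma$ contained in every $\Gamma_i$. For each $i$ and each coset $\gamma\Gamma_i$, take the family $\{\gamma\gamma'W_i:\gamma'\in\Gamma_i\}$. These finitely many families have the required properties.
\end{proof}

\subsection{The induction}

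By a \emph{chamber} of $\mathcal W_j$ we mean a component of the complement in $\HH$ of the interiors of the walls in $\mathcal W_j$. Chambers are simply connected by van Kampen's theorem, since their boundary components are planes.

\begin{proposition}\label{prop:comb}
Let $H\leq\Gamma_0$ be any subgroup, and fix $j$. If the stabilizer in $H$ of every chamber of $\mathcal W_j$ has an embeddable von Neumann algebra, then $LH$ is embeddable.
\end{proposition}

\begin{proof}
The manifold $M=H\backslash\HH$ is the union of the images $M_v$ of the chambers and the images $Y_a\times[-R,R]$ of the walls. Each $Y_a$ is a connected covering of the same closed surface $S$. Each $\pi_1(M_v)$ maps isomorphically onto a chamber stabilizer.

Let $Z\subseteq M$ be the union of all $M_v$ and of one arc $\{y_a\}\times[-R,R]$ for each $a$. Then $Z$ is connected and $\pi_1(Z)\to H$ is surjective. Put $\tilde H=\pi_1(Z)*\F_2$, and send $\F_2$ to the identity of $H$. The group $\tilde H$ is the free product of the groups $\pi_1(M_v)$ and a countable free group, so $L\tilde H$ is embeddable. The kernel $K$ of $\tilde H\to H$ meets every conjugate of every $\pi_1(M_v)$ trivially. It is therefore free by the Kurosh subgroup theorem, and it is nonabelian.

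The universal cover of $Z$ gives a lift to $\tilde H$ of the $H$-bundle $\HH\to M$ over $\bigcup_vM_v$. On the two sides of $Y_a\times[-R,R]$ we thus have two lifts of the same $H$-bundle over $Y_a$. Take $m$ copies of the flat bundle over $\bigcup_vM_v$, and fill in each wall by Proposition \ref{prop:interp}. The result is a traceless graded connection for the $H$-graded algebra $M_m(L\tilde H)$. By Lemma \ref{lem:walls}(2), its curvature has norm at most $\eps_0$. Theorem \ref{thm:flat} embeds $LH$ into $M_m(L\tilde H)*L\F_\infty$, which is embeddable.
\end{proof}

\begin{theorem}\label{thm:main}
If $\Gamma$ is a finitely generated discrete subgroup of $\PSL_2(\C)$, then $L\Gamma$ embeds into $L\F_2$.
\end{theorem}

\begin{proof}
Assume first that $\Gamma$ is a lattice. By Selberg's lemma we may assume that it is torsion-free. Take $\Gamma_0$ and $\mathcal W_1,\dots,\mathcal W_n$ from Lemma \ref{lem:walls}. We prove the following statement by downward induction on $j$:
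\begin{quote}
If $H\leq\Gamma_0$ preserves a chamber of each of $\mathcal W_1,\dots,\mathcal W_j$, then $LH$ is embeddable.
\end{quote}

Let $j=n$, and suppose that $H$ contains a loxodromic element $\gamma$. Its fixed points are separated by the limit set of some wall $W\in\mathcal W_i$. Every orbit of $\langle\gamma\rangle$ in $\HH$ then meets both components of $\HH\setminus W$. This is impossible, since $\gamma$ preserves a chamber of $\mathcal W_i$. So $H$ is a torsion-free discrete group without loxodromic elements. It is therefore abelian, and $LH$ is embeddable.

The step from $j$ to $j-1$ is Proposition \ref{prop:comb}. For $j=0$ we conclude that $L\Gamma_0$ is embeddable, and hence so is $L\Gamma$.

For a general finitely generated discrete group we may again assume that $\Gamma$ is torsion-free. If it is elementary, it is abelian. Otherwise, Scott's core theorem and Thurston's hyperbolization theorem show that $\Gamma$ is isomorphic to a geometrically finite Kleinian group, see \cite{Mor84}. By a theorem of Brooks \cite{Bro86}, such a group has a quasiconformal deformation contained in a lattice. Thus $\Gamma$ is isomorphic to a subgroup of a lattice, and the first part applies.
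\end{proof}

\section{A few consequences}\label{sec:cons}

We write $h$ for the $1$-bounded entropy; see \cite{HJK21} for its definition and basic properties. We use $L^2$-rigidity in the sense of \cite{Pet09,PS12}, where the derivation may be defined on a larger tracial von Neumann algebra. We make no claim about derivations defined only on $L\Gamma$.

\begin{corollary}\label{cor:lattice}
Let $\Gamma$ be a lattice in $\PSL_2(\C)$.
\begin{enumerate}
\item $L\Gamma$ is a nonamenable subfactor of $L\F_2$ that is not isomorphic to an interpolated free group factor.
\item $L\Gamma$ is not $L^2$-rigid, although $\beta^{(2)}_1(\Gamma)=0$.
\item Each of $L\Gamma$ and $L\F_2$ embeds into the other, although $\Gamma$ has no treeable free probability measure preserving action.
\end{enumerate}
\end{corollary}

\begin{proof}
The group $\Gamma$ is icc, finitely presented and residually finite. It contains $\F_2$, and its $\ell^2$-Betti numbers vanish \cite{Luc02}. By \cite{Shl21}, a finitely presented sofic group with $\beta_1^{(2)}=0$ has $h(L\Gamma)<\infty$. Interpolated free group factors have $h=\infty$. Together with Theorem \ref{thm:main}, this proves (1).

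The word length on $\F_2$ comes from a closable real derivation of $L\F_2$ into a multiple of the coarse bimodule, and the associated resolvents are compact. Compact operators cannot converge to the identity uniformly on the unit ball of the diffuse subalgebra $L\Gamma$. This proves (2).

A group with a treeable free action and $\beta_1^{(2)}=0$ is amenable \cite{Gab02}, which gives (3).
\end{proof}

Theorem \ref{thm:main} also makes random matrix results for $L\F_2$ available for Kleinian groups. By the work of Hayes \cite{Hay22} and the strong convergence theorems of \cite{BC22,BoC23}, a diffuse subalgebra $\mathsf Q\subseteq L\F_2$ with $h(\mathsf Q:L\F_2)=0$ is amenable. In particular, two amenable subalgebras of $L\F_2$ with diffuse intersection generate an amenable algebra. This Peterson--Thom property passes to $L\Gamma$ for every finitely generated Kleinian group $\Gamma$. For a lattice we also get
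\[
0<h(L\Gamma:L\F_2)\leq h(L\Gamma)<\infty .
\]
The formula $h(\mathsf M^t)=t^{-2}h(\mathsf M)$ of \cite{HJK21} then shows that the subfactor $L\Gamma\subseteq L\F_2$ has trivial fundamental group.

\end{document}
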